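\documentclass[12pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem*{EL}{Encoding Lemma}
\newtheorem*{TL}{Two-Letter Lemma}
\newtheorem*{ET}{Encoding Theorem}
\newtheorem*{SaL}{Sampling Lemma}
\newtheorem*{DT}{Decoding Theorem}
\newtheorem*{DimT}{Dimension Theorem}
\newtheorem*{TC}{Toeplitz Corollary}
\newtheorem*{theorem}{Theorem}

\def \s {\sigma}
\def \w {\omega}
\def \ZZ {\mathbb Z}
\def \NN {\mathbb N}
\def \RR {\mathbb R}
\def \FF {\mathbb F}
\def \nlni {\newline\noindent}

\title[Conjugacy and Dimension]{Conjugacy of Symbolic Minimal Sets
Gets Harder with the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37B10; Secondary 03E15, 37A20}
\keywords{Minimal subshift, Toeplitz subshift, topological conjugacy,
Borel reducibility, hyperfinite equivalence relation}

\begin{document}

\begin{abstract}
For every $d\ge1$, topological conjugacy of minimal
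$\ZZ^{d+1}$-subshifts is strictly more complicated, in the sense of Borel
reducibility, than that of minimal $\ZZ^d$-subshifts. Conjugacy of Toeplitz
subshifts is not hyperfinite over $\ZZ^2$, nor over any countable residually
finite group that is not locally virtually cyclic. This gives a negative
answer to a question of Sabok and Tsankov about amenable groups.
\end{abstract}

\maketitle

\section*{Introduction}

The {\em period-doubling sequence}
$$0100\ 0101\ 0100\ 0100\dots$$
is fixed by the substitution $0\mapsto01$, $1\mapsto00$. The two-sided
sequences all of whose blocks occur in it form the {\em Toeplitz minimal
set}~$T$. Coven, Keane and LeMasurier \cite{CKL08} described the systems
that are topologically conjugate to $T$, and those conjugate to its double
cover, the Morse minimal set. For minimal sets generated by substitutions,
conjugacy is now known to be decidable \cite{DL22}. Behind such results lies
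a general question: how hard is it to classify {\em all\/} symbolic minimal
sets up to conjugacy? We show that the answer depends on the dimension, and
that each new dimension makes the problem strictly harder.

Let $G$ be a countable group and $B\subset\NN$ a finite alphabet. The group
acts on $B^G$ by
$$(\s^gx)(h):=x(hg).$$
A {\em minimal set over $G$}, or minimal subshift, is a nonempty closed
invariant subset of some $B^G$ in which every orbit is dense. It is {\em
free\/} if all stabilizers are trivial. A point $x$ is {\em Toeplitz\/} if
every $h\in G$ lies in a coset of a finite-index normal subgroup on which
$x$ is constant. The orbit closure of such a point is minimal and is also
called Toeplitz. A {\em conjugacy\/} is a homeomorphism that commutes with
the action. Every conjugacy is a block code, i.e.\ is given by a local rule,
so conjugacy classes are countable.

The minimal sets over $G$ form a standard Borel space, whose Borel sets are
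generated by the conditions that a given block occur. Freeness and the
Toeplitz property are Borel conditions, and conjugacy is a Borel equivalence
relation \cite{GJS16,ST17}. For equivalence relations $E$ and $E'$, one
writes $E\le_B E'$ if there is a Borel map $\theta$ such that
$$x\mathrel{E}y\iff\theta(x)\mathrel{E'}\theta(y),$$
and $E<_BE'$ if in addition $E'\not\le_BE$. A Borel equivalence relation
with countable classes is {\em hyperfinite\/} if it is an increasing union
of Borel equivalence relations with finite classes, {\em treeable\/} if its
classes are the components of an acyclic Borel graph, and {\em universal\/}
if every other one reduces to it. Hyperfinite relations are treeable. See
\cite{JKL02} for this background.

Without minimality the group $\ZZ$ already gives a universal relation
\cite{Cl09}, so the dimension makes no difference. Gao, Jackson and Seward
\cite[Problem~9.4.11]{GJS16} asked for the complexity of conjugacy of free
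minimal sets over each countable group, and showed that it is hyperfinite
over locally finite groups. Sabok and Tsankov \cite{ST17} proved that
conjugacy of free Toeplitz minimal sets is not hyperfinite over
non-amenable residually finite groups. They asked
\cite[Question~1.3]{ST17} whether Toeplitz conjugacy is hyperfinite over
$\ZZ$, and whether it is so over every amenable residually finite group.
Over $\ZZ$, hyperfiniteness has been proved for several special classes
\cite{Ka17,DP25,GLPS25}.

Let $E_d$ denote conjugacy of minimal sets over $\ZZ^d$. Our main result,
the Dimension Theorem, is that
$$E_1<_BE_2<_BE_3<_B\cdots,$$
and that the same holds for Toeplitz minimal sets. In the last section we
answer the second question of Sabok and Tsankov: hyperfiniteness fails over
every countable residually finite group that has a finitely generated
subgroup which is not virtually cyclic. We do not settle their question
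for~$\ZZ$.

The proof of the Dimension Theorem uses a single test relation. Throughout,
$d\ge1$ and
$$A:=\FF_2^2,\qquad \Omega:=A^{\ZZ^d},$$
and $m$ is the uniform product measure on $\Omega$. An {\em automorphism\/}
is a conjugacy of the full shift $\Omega$ with itself; the shifts $\s^u$ are
examples. We try to store a {\em point\/} $\w\in\Omega$ in a {\em minimal
set\/} $X_\w$, so that automorphisms acting on $\w$ become conjugacies. This
can be done over $\ZZ^{d+1}$. It cannot be done over $\ZZ^d$, because all
blocks of side $n$ in $X_\w$ would have to carry the same information, in an
amount proportional to $n^d$.

We write $|\cdot|$ for the maximum norm and put
$\Lambda_n:=\{u\in\ZZ^d:|u|\le n\}$. A block code over $\ZZ^d$ has {\em
radius\/} $n$ if its local rule reads only~$\Lambda_n$.

\section*{Encoding in Dimension $d+1$}

This section constructs the minimal sets $X_\w$. The two lemmas are stated
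for arbitrary groups, since we will use them again in the last section.

Let $V$ be a countable set on which $\ZZ^d$ acts, written $v\mapsto v+u$.
Every automorphism $\gamma$ acts on $A^V$ through its local rule: the letter
$(\gamma\w)(v)$ is the value at $0$ of the image under $\gamma$ of the point
$u\mapsto\w(v+u)$. This is a group action, and for $V=\ZZ^d$ it is the usual
one.

Let $Y\subseteq B^G$ be a minimal set. A {\em layout\/} of $V$ in $Y$ is a
family of nonempty clopen sets $Z_v\subseteq Y$, $v\in V$, for which there
are an integer $k$ and a finite set $F\subseteq G$ such that
\nlni (i) no point of $Y$ lies in $Z_v$ for more than $k$ values of $v$,
\nlni (ii) if $y\in Z_v$ and $e\in\{\pm e_1,\dots,\pm e_d\}$ is a signed
basis vector, then $\s^fy\in Z_{v+e}$ for some $f\in F$.

\begin{EL}
Suppose that $V$ has a layout in $Y$. Then there are an alphabet $C$ with
$$|C|\le|B|\bigl(1+4(k|F|)^{2d}\bigr)^k$$
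and a one-to-one Borel map $\w\mapsto X_\w$ from $A^V$ to the minimal sets
in $C^G$ such that $X_{\gamma\w}$ is conjugate to $X_\w$ for every $\w$ and
every automorphism $\gamma$. If $Y$ is free, so is every $X_\w$. If $Y$ is
Toeplitz, so is every $X_\w$.
\end{EL}

\begin{proof}
Fix linear orders on $V$ and $F$. For $y\in Y$, let $\ell(y)$ be the ordered
list of those $v$ with $y\in Z_v$. Every nonempty open set contains a point
at which the length of the list is maximal for that set, and $\ell$ is
constant near such a point. Hence $\ell$ is locally constant on a dense open
set. By Baire's theorem there is a point $y_0$ whose whole orbit lies in
this set. If $Y$ is Toeplitz, its Toeplitz points form a dense $G_\delta$
\cite[Section~2]{ST17}, and we take $y_0$ among them.

For $\w\in A^V$ and $y\in Y$, let the letter $c^\w(y)$ consist of $y(1_G)$
followed by one {\em slot\/} for each $v$ in $\ell(y)$. The slot of $v$
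holds $\w(v)$ and $2d$ {\em pointers}. The pointer for the signed basis
vector $e$ is the pair $(f,j)$, where $f$ is the first element of $F$ with
$\s^fy\in Z_{v+e}$, and $j$ is the place of $v+e$ in $\ell(\s^fy)$. The
label $v$ itself is not recorded, so the number of possible letters is as
stated. Define
$$x^\w(g):=c^\w(\s^gy_0),$$
and let $X_\w$ be the orbit closure of $x^\w$. A block occurs in $X_\w$ if
and only if it occurs in $x^\w$, so $\w\mapsto X_\w$ is Borel.

The function $c^\w$ is locally constant at every point of the orbit of
$y_0$. Therefore
\begin{equation}\tag{$*$}
\s^gx^\w\text{ is as close as we wish to }x^\w
\text{ once }\s^gy_0\text{ is close enough to }y_0.
\end{equation}
It follows that $x^\w$ is uniformly recurrent, and Toeplitz if $y_0$ is. So
$X_\w$ is minimal. Erasing the slots maps $X_\w$ onto $Y$, so $X_\w$ is free
if $Y$ is. By $(*)$, the only point of $X_\w$ that is mapped to $y_0$ is
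$x^\w$. Thus $X_\w$ determines $x^\w$. It also determines $\w$, because the
orbit of $y_0$ meets every~$Z_v$.

The pointer $(f,j)$ for $e$ in the slot of $v$ at the site $g$ leads to the
$j$th slot at the site $fg$, which is a slot of $v+e$. By following
boundedly many pointers we can therefore read all the letters $\w(v+u)$
needed to compute $(\gamma\w)(v)$. This gives a block code $\Phi_\gamma$ on
$C^G$ with $\Phi_\gamma(x^\w)=x^{\gamma\w}$ for all $\w$. (Where a pointer
leads to a missing slot, the rule is defined arbitrarily.) The codes
$\Phi_\gamma$ and $\Phi_{\gamma^{-1}}$ are inverse to each other on the
orbits of $x^\w$ and $x^{\gamma\w}$, and hence on their closures.
\end{proof}

\noindent{\bf Remark.} Coding an orbit by a function that is continuous
along it is the usual semicocycle construction of almost one-to-one
extensions; see \cite{Do05}.

\smallskip

The next lemma serves only to reduce the alphabet to $\{0,1\}$, which is the
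setting of \cite{ST17}.

\begin{TL}
The following holds for all sufficiently large $q$. If $G_0$ is a normal
subgroup of index $q$ in $G$ and $|C|\le2^{\lfloor q/24\rfloor}$, then there
is a one-to-one Borel map from the minimal sets in $C^{G_0}$ to the minimal
sets in $\{0,1\}^G$ that takes conjugate sets to conjugate sets, free sets
to free sets, and Toeplitz sets to Toeplitz sets.
\end{TL}

\begin{proof}
Let $N$ be a uniformly random subset of $Q:=G/G_0$. For $a\ne1$ in $Q$ there
are at least $q/3$ disjoint pairs $(b,ba)$. Independently and with
probability $1/4$, each has $b\in N$ and $ba\notin N$. By Hoeffding's
inequality, $|Na\setminus N|\le q/24$ with probability at most $e^{-q/96}$.
So for large $q$ we can fix $N$ with $|Na\setminus N|>q/24$ for all $a\ne1$.
Choose $D\subseteq Q\setminus N$ with $\lfloor q/24\rfloor$ elements, and
regard $C$ as a subset of $\{0,1\}^D$.

Fix a representative $t_b$ of each coset $b\in Q$. For $x\in C^{G_0}$ and
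$h\in G_0$, let $\tilde x(t_bh)$ be $1$ if $b\in N$, the $b$th digit of
$x(h)$ if $b\in D$, and $0$ otherwise. The map $x\mapsto\tilde x$ is a
$G_0$-equivariant embedding into the set $\Delta$ of points that equal $1$
on the cosets in $N$ and $0$ on the cosets outside $N\cup D$. Since
$Na\not\subseteq N\cup D$ for $a\ne1$, the $q$ sets $\s^{t_b}\Delta$ are
pairwise disjoint.

To a minimal set $X$ assign
$$\tilde X:=\{\s^g\tilde x:g\in G,\ x\in X\}.$$
This is a disjoint union of $q$ copies of $X$. They are permuted
transitively by $G$, each with stabilizer $G_0$. So $\tilde X$ is minimal,
and it is free if $X$ is. If $x$ is Toeplitz then so is $\tilde x$. The
assignment is Borel, and $X$ is recovered from $\tilde X\cap\Delta$. By
disjointness, a conjugacy $\varphi:X\to X'$ gives a well-defined conjugacy
$\s^g\tilde x\mapsto\s^g\widetilde{\varphi(x)}$.
\end{proof}

\begin{ET}
There is a one-to-one Borel map $\w\mapsto X_\w$ from $\Omega$ to the free
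Toeplitz minimal sets in $\{0,1\}^{\ZZ^{d+1}}$ such that $X_{\gamma\w}$ is
conjugate to $X_\w$ for every $\w$ and every automorphism~$\gamma$.
\end{ET}

\begin{proof}
Let $Y$ be the product of $d+1$ copies of $T$, each shifted by its own
coordinate of $\ZZ^{d+1}$. This is a free Toeplitz minimal set, and it
factors onto the translation action of $\ZZ^{d+1}$ on $\ZZ_2^{d+1}$, where
$\ZZ_2$ denotes the $2$-adic integers. It is enough to find a layout of
$V=\ZZ^d$ in $Y$. We can then apply the Encoding Lemma, followed by the
Two-Letter Lemma for a subgroup $n\ZZ^{d+1}\cong\ZZ^{d+1}$ with $n$ large.

\smallskip

(1) We define a periodic set $P(v)\subseteq\RR^d\times\RR$ for every
$v\in\RR^d$. For $|v|\le1$, put $P(v):=(v+2\ZZ^d)\times(1+2\ZZ)$. For
$|v|\ge1$, write $t:=|v|$ and $\theta:=v/t$, and let $M$ range over
$1,2,4,\dots$. On the shell $M\le t\le3M/2$, put
\begin{equation}\tag{a}
P(v):=(M\theta+2M\ZZ^d)\times\bigl(\pm(2t-M)+4M\ZZ\bigr),
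\end{equation}
where both signs are taken. On the shell $3M/2\le t\le2M$, put
$w:=(2t-2M)\theta$ and
\begin{equation}\tag{b}
P(v):=\bigl(w-2|w|\{0,1\}^d+4M\ZZ^d\bigr)\times(2M+4M\ZZ).
\end{equation}
In (a) the points move along vertical walls to a new floor. In (b) they move
along that floor and merge.

The formulas agree where the shells meet. At $t=M$, both (a) and the formula
for the preceding region give $(v+2M\ZZ^d)\times(M+2M\ZZ)$. At $t=3M/2$,
both (a) and (b) give $(M\theta+2M\ZZ^d)\times(2M+4M\ZZ)$.

On $\{|v|\ge M\}$ the map $v\mapsto M\theta$ is $2$-Lipschitz. On the shell
of (b), therefore, $w=2v-2M\theta$ is $6$-Lipschitz, while $|w|=2t-2M$ is
$2$-Lipschitz. So $P$ is $10$-Lipschitz for the Hausdorff distance on the
unit ball and on each shell. Cutting a line segment where it passes from one
region to the next shows that $P$ is $10$-Lipschitz on~$\RR^d$.

For $v\in\ZZ^d$, let $P_v\subseteq\ZZ^{d+1}$ be obtained from $P(v)$ by
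rounding all coordinates down. Every point of $P_v$ is within distance $11$
of each $P_{v\pm e_i}$.

\smallskip

(2) We claim that each $z\in\ZZ^{d+1}$ lies in $P_v$ for only boundedly many
$v$, with a bound depending only on $d$. We may disregard $v=0$. Some
coordinate of $\theta$ is $\pm1$, so in case (a) one of $z_1,\dots,z_d$ is
an odd multiple of $M$. In case (b), $z_{d+1}$ is an odd multiple of $2M$.
An integer is an odd multiple of at most one power of $2$. Hence at most
$d+1$ shells contribute to~$z$.

Fix one shell. Each point of $P(v)$ has the form $p(v)+4Mn$, with
$n\in\ZZ^{d+1}$ and
$$p(v)=\bigl(M\theta+2M\eta,\ \pm(2t-M)\bigr)\quad\text{or}\quad
p(v)=\bigl(w-2|w|\eta,\ 2M\bigr)$$
in cases (a) and (b) respectively, where $\eta\in\{0,1\}^d$. As
$|p(v)|\le6M$, only boundedly many $n$ can give a point that rounds to $z$.
So we may fix $n$, $\eta$, the sign in case (a), and a face $\theta_i=1$ or
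$\theta_i=-1$. If $v$ and $v'$ both give $z$ with these choices, then
$|p(v)-p(v')|<1$.

In case (a) this gives $|t-t'|<1/2$ and $|\theta-\theta'|<1/M$, so
$|v-v'|<2$. In case (b), the $i$th coordinate of $p(v)$ is
$(\theta_i-2\eta_i)|w|$, and the coefficient is a fixed odd integer. Hence
$\bigl||w|-|w'|\bigr|<1$, and then $|w-w'|<3$. Since $v=w/2+Mw/|w|$ and
$|w|,|w'|\ge M$, we get $|v-v'|<8$. This proves the claim.

\smallskip

(3) Each $P_v$ is nonempty and invariant under $2^j\ZZ^{d+1}$ for some $j$.
So it is the trace on $\ZZ^{d+1}$ of a clopen subset of $\ZZ_2^{d+1}$. Let
$Z_v$ be the preimage of this clopen set in $Y$. Each instance of (i) or
(ii) involves only finitely many of these sets, and $\ZZ^{d+1}$ is dense in
$\ZZ_2^{d+1}$. Thus (i) follows from (2), and (ii) follows from~(1).
\end{proof}

\section*{Decoding in Dimension $d$}

We now show that the extra dimension was necessary. The difficulty is that
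the conjugacy from $X_\w$ to $X_{\gamma\w}$ may depend on $\w$ and have
unbounded radius. A single local rule will work outside a set of small
measure, but its errors accumulate along long compositions. We correct them
by majority vote, using the following automorphisms.

\begin{SaL}
There is a finite set $\Sigma$ of $m$-preserving automorphisms, closed under
inverses, with the following property. If $E\subseteq\Omega$ is Borel and
$m(E)\le1/4$, then
$$m\{\w:\gamma\w\in E\text{ for at least half of the }\gamma\in\Sigma\}
\le2^{-d-1}m(E).$$
\end{SaL}

\begin{proof}
The ring $R:=\FF_2[t_1^{\pm1},\dots,t_d^{\pm1}]$ acts on $\FF_2^{\ZZ^d}$,
with $t_i$ acting as $\s^{e_i}$. So $GL_2(R)$ acts on $\Omega$ by linear,
and hence $m$-preserving, automorphisms. The characters
$\chi_\xi(\w):=(-1)^{(\xi\w)(0)}$, indexed by the row vectors $\xi\in R^2$,
form an orthonormal basis of $L^2(m)$, and
$\chi_\xi\circ\gamma=\chi_{\xi\gamma}$.

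Consider the two groups
$$\left\{\begin{pmatrix}1&a\\0&1\end{pmatrix}\right\},\qquad
\left\{\begin{pmatrix}1&0\\a&1\end{pmatrix}\right\}
\qquad\bigl(a\in t_1\FF_2[t_1]\bigr).$$
A nontrivial element of the first takes a column $(p,p')$ of polynomials in
$t_1$ with $\deg p<\deg p'$ to one with $\deg p>\deg p'$. A nontrivial
element of the second does the reverse. By the ping-pong lemma, these two
infinite groups generate their free product. Hence $SL_2(R)$ contains a free
group of rank $K:=2^{d+6}$. Let $\Sigma$ consist of its free generators and
their inverses.

If $\gamma\in SL_2(R)$ fixes a nonzero vector, then $(\gamma-1)^2=0$, so
$\gamma^2=1$. The free group therefore permutes the nontrivial characters
freely, and its representation on the functions of mean zero is a multiple
of the regular representation. By Kesten's formula \cite{Kes59}, the
operator $\Pi\phi:=|\Sigma|^{-1}\sum_{\gamma\in\Sigma}\phi\circ\gamma$ has
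norm $\sqrt{2K-1}/K$ on these functions. Thus
$$\|\Pi1_E-m(E)\|_2^2\le\frac2K\,m(E)=2^{-d-5}m(E).$$
On the set in the statement, $\Pi1_E-m(E)\ge1/4$. Chebyshev's inequality
finishes the proof.
\end{proof}

\begin{DT}
There is no countable-to-one Borel map $\w\mapsto X_\w$ from $\Omega$ to the
minimal sets over $\ZZ^d$ such that $X_{\gamma\w}$ is conjugate to $X_\w$
for every $\w$ and every automorphism~$\gamma$.
\end{DT}

\begin{proof}
Suppose that there is such a map. By the Lusin--Novikov theorem
\cite[18.10]{Kec95}, $\Omega$ has a countable Borel partition such that the
map is one-to-one on each piece. On the $i$th piece, rename each letter $b$
as $\langle b,i\rangle$, using a bijection $\NN^2\to\NN$. This changes no
conjugacy class, so we may assume that the map is one-to-one.

Take $\Sigma$ from the Sampling Lemma, and $\rho\ge1$ such that every member
of $\Sigma$ has radius $\rho-1$. Put
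$$J:=\{-\rho,\rho\}^d,\qquad S:=\{\s^u\gamma:u\in J,\ \gamma\in\Sigma\},
\qquad\varepsilon:=2^{-d-3}.$$

\smallskip

(1) We first find a Borel set of {\em good\/} points, of measure at least
$1-\varepsilon$, a finite alphabet $B$, an integer $r\ge1$, block codes
$\Phi_s$ $(s\in S)$ of radius $r$ from $B^{\ZZ^d}$ to itself, and a map
$\psi:B^{\ZZ^d}\to A^{\Lambda_\rho}$ that reads only $\Lambda_r$, such that
\begin{equation}\tag{$**$}
x\in B^{\ZZ^d},\qquad\psi(x)=\w|_{\Lambda_\rho},\qquad
\Phi_s(x)\in X_{s\w}\quad(s\in S)
\end{equation}
whenever $\w$ is good and $x\in X_\w$.

Enumerate the local rules on all finite alphabets. Let $c(\w)$ consist of
$\w|_{\Lambda_\rho}$ and, for each $s\in S$, the first rule that maps $X_\w$
into $X_{s\w}$. Then $c$ is Borel and takes countably many values. Let
$L_n(\w)$ be the set of $\Lambda_n$-blocks of $X_\w$. Each $L_n$ is a
function of $L_{n+1}$. Since $\w\mapsto X_\w$ is one-to-one, these functions
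generate the Borel sets of $\Omega$ \cite[15.2]{Kec95}. So there are an $n$
and a function $c'$ such that $c(\w)=c'(L_n(\w))$ outside a set of measure
at most $\varepsilon/2$.

Call $\w$ good if this equality holds, the letters of $X_\w$ and of all the
$X_{s\w}$ lie in $B$, the rules in $c(\w)$ have radius at most $r$, and
every $\Lambda_r$-block of $X_\w$ contains every member of $L_n(\w)$. For
each $\w$ the last condition holds for all large $r$, by minimality. So we
can choose $B=\{0,\dots,b\}$ and $r$ so large that the good points have
measure at least $1-\varepsilon$.

To define $\Phi_s(x)$ at a site $z$, collect the $\Lambda_n$-blocks that
occur in $x$ within $z+\Lambda_r$, apply $c'$ to this set, and use at $z$
the resulting rule for $s$. If some step is undefined or the result is not
in $B$, write $0$. Define $\psi(x)$ in the same way, using the site $0$ and
the first entry of $c'$. If $\w$ is good and $x\in X_\w$, the set collected
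at every site is $L_n(\w)$. This proves~$(**)$.

\smallskip

(2) For $j\ge\rho$ we construct a map $D_j:B^{\ZZ^d}\to A^{\Lambda_j}$ that
reads only $\Lambda_{jr}$. Call $\w$ {\em $j$-correct\/} if it is good and
$D_j(x)=\w|_{\Lambda_j}$ for every $x\in X_\w$. Let $N_j$ be the Borel set
of points that are not $j$-correct. We will show that
$$m(N_j)\le2\varepsilon\qquad\text{for all }j\ge\rho.$$

Start with $D_\rho:=\psi$, and suppose that $D_j$ has been constructed.
Given $x$ and $\gamma\in\Sigma$, place the block
$D_j(\Phi_{\s^u\gamma}(x))$ on $u+\Lambda_j$, for each $u\in J$. Settle
conflicts on overlaps by a fixed order on $J$. These $2^d$ cubes cover
$\Lambda_{j+\rho}$. Applying the local rule of $\gamma^{-1}$ therefore gives
a $\Lambda_{j+1}$-block, the {\em vote\/} of $\gamma$. Let $D_{j+1}(x)$ be
the block that gets more than half of the votes, or the zero block if there
is none. This reads only $\Lambda_{(j+1)r}$.

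Put $E:=\bigcup_{u\in J}\s^{-u}N_j$, so that
$m(E)\le2^{d+1}\varepsilon=1/4$. Let $\w$ be good, let $x\in X_\w$, and
suppose that $\gamma\w\notin E$. Each $\s^u\gamma\w$ is then $j$-correct,
and $\Phi_{\s^u\gamma}(x)\in X_{\s^u\gamma\w}$. So the block assembled on
$\Lambda_{j+\rho}$ is the restriction of $\gamma\w$, and $\gamma$ votes for
$\w|_{\Lambda_{j+1}}$. Hence a good point $\w$ is $(j+1)$-correct unless
$\gamma\w\in E$ for at least half of the $\gamma$. By the Sampling Lemma,
$$m(N_{j+1})\le\varepsilon+2^{-d-1}m(E)\le2\varepsilon.$$

\smallskip

(3) Finally we count information. Let $H$ denote Shannon entropy, with
logarithms to base $2$. Fix $k_0\ge1$ with $2^{k_0}\ge\rho$, and let
$L>k_0$. Choose $\w$ at random according to $m$. If $\w$ is good, let $W_L$
be the lexicographically first cubical block of side $3r2^L$ in $X_\w$.
Otherwise let $W_L$ be the zero block of that size. For $k=L-1,\dots,k_0$,
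cut $W_{k+1}$ into $2^d$ equal cubes $W_{k+1}^{(i)}$. Choose an index $i_k$
uniformly, independently of all earlier choices, and put
$$W_k:=W_{k+1}^{(i_k)},\qquad a_k:=\w|_{\Lambda_{2^k}}.$$

The block $a_k$ is uniformly distributed, and
$H(a_k)=2(2^{k+1}+1)^d\ge4\cdot2^{kd}$. A cube of side $3r2^k$ contains a
translate of $\Lambda_{r2^k}$, and $X_\w$ is shift invariant. So by (2), a
fixed function of $W_k$ equals $a_k$ with probability at least
$1-2\varepsilon\ge3/4$. Fano's inequality gives
$H(a_k\mid W_k)\le1+\frac14H(a_k)$, which is equivalent to
$$H(W_k\mid a_k)\le H(W_k)-\tfrac34H(a_k)+1.$$
On the other hand,
\begin{align*}
H(W_{k+1})&\le H(a_k)+\sum_iH\bigl(W_{k+1}^{(i)}\mid a_k\bigr)\\
&=H(a_k)+2^dH(W_k\mid a_k,i_k)\le H(a_k)+2^dH(W_k\mid a_k).
\end{align*}
Since $2^{-d}\le1/2$, the two inequalities give
$$2^{-d}H(W_{k+1})\le H(W_k)-\tfrac14H(a_k)+1\le H(W_k)-2^{kd}+1.$$
Thus $h_k:=2^{-kd}H(W_k)$ satisfies $h_{k+1}\le h_k-1/2$ for $k_0\le k<L$.
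But $0\le h_k\le(3r)^d\log|B|$, and these bounds do not depend on $L$. For
large $L$ this is a contradiction.
\end{proof}

\noindent{\bf Remark.} Step (2) adapts von Neumann's method of restoring a
noisy computation by majority votes \cite{vN56}. The use of a spectral gap
to choose the voters is familiar from expander graphs \cite{HLW06}. Step (3)
is a finite form of the fact that entropy is affine. Distinguishing systems
by a rate of growth of information is in the spirit of slow entropy
\cite{KT97}.

\smallskip

Putting the two theorems together, we obtain the main result.

\begin{DimT}
Let $d\ge1$. No countable-to-one Borel map from the free Toeplitz minimal
sets in $\{0,1\}^{\ZZ^{d+1}}$ to the minimal sets over $\ZZ^d$ takes
conjugate sets to conjugate sets. Consequently
\nlni (a) $E_d<_BE_{d+1}$,
\nlni (b) the same holds for the restrictions of these relations to Toeplitz
minimal sets, and for their restrictions to the alphabet $\{0,1\}$.
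\end{DimT}

\begin{proof}
The composition of such a map with the map of the Encoding Theorem would
contradict the Decoding Theorem. A reduction is countable-to-one because
conjugacy classes are countable. So in none of the cases is there a
reduction from dimension $d+1$ to dimension $d$. For a reduction in the
other direction, extend each point of a minimal set over $\ZZ^d$ so that it
is constant along the new coordinate. This preserves the alphabet,
minimality and the Toeplitz property, and two extended sets are conjugate
exactly when the original ones are.
\end{proof}

\noindent{\bf Remark.} In particular, no $E_d$ is universal. The first
infinite strictly increasing chains of Borel equivalence relations with
uncountably many countable classes were found by Adams and Kechris
\cite{AK00}. The closest analogue of our result is the theorem of Thomas
\cite{Th03} that isomorphism of torsion-free abelian groups of rank $n$
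becomes strictly harder as $n$ grows. Those proofs rest on cocycle
superrigidity, which is not used here.

\section*{Minimal sets over other groups}

The Encoding Lemma also gives a lower bound over a large class of groups.
For this purpose it is enough to lay out finite cycles in place of $\ZZ^d$.

We use four known facts. Every countable group has a free minimal set
\cite{GJS16}. Every countably infinite residually finite group has a free
Toeplitz minimal set on two letters \cite[Section~4]{ST17}. Treeability
passes to restrictions and to Borel subrelations \cite[Section~3]{JKL02}.
Finally, if $\Gamma$ is the product of $\ZZ$ and a non-abelian free group,
then the orbit relation of an essentially free, probability-preserving
action of $\Gamma$ is not treeable, because $\Gamma$ is non-amenable and has
fixed price one \cite{Ga00}.

\begin{theorem}
Let $G$ be a countable group that has a finitely generated subgroup with one
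end. Then conjugacy of free minimal sets over $G$ is not treeable. If $G$ is
residually finite, then conjugacy of free Toeplitz minimal sets in
$\{0,1\}^G$ is not treeable.
\end{theorem}

\begin{proof}
(1) Let $H$ be the subgroup and $S$ a finite symmetric generating set. Give
$H$ the edges $\{h,sh\}$, $s\in S$. Let $Y$ be a free minimal set over $G$.
Taking $d=1$, we construct a layout in $Y$ of
$$V:=\bigsqcup_{n\ge1}\ZZ/2n\ZZ,$$
with $k=2$ and $F=S\cup\{1_G\}$.

Fix $y\in Y$. We build clopen sets
$\varnothing=W_0\subseteq W_1\subseteq\cdots$ such that each
$$U_n:=\{h\in H:\s^hy\notin W_n\}$$
spans a connected graph with one end. Given $W_{n-1}$, choose a simple path
$p_1,\dots,p_n$ in $U_{n-1}$. Removing it leaves exactly one infinite
component, whose complement $K$ in $U_{n-1}$ is finite. Choose a finite
connected set $L\subseteq U_{n-1}\setminus K$ that contains every neighbor
of $K$ in $U_{n-1}\setminus K$. Since $Y$ is free, $y$ has a clopen
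neighborhood $O_n$ such that the sets $\s^hO_n$, $h\in K\cup L$, are
pairwise disjoint. Shrink $O_n$ so that, for each $h\in K\cup L\cup SK$, the
set $\s^hO_n$ is either contained in $W_{n-1}$ or disjoint from it. Put
$$W_n:=W_{n-1}\cup\bigcup_{h\in K}\s^hO_n.$$

Let $a$ range over the elements of $H$ with $\s^ay\in O_n$. The sets
$(K\cup L)a$ are pairwise disjoint subsets of $U_{n-1}$, and $U_n$ is
obtained by deleting the sets $Ka$. Every neighbor of $Ka$ in
$U_{n-1}\setminus Ka$ lies in the connected set $La\subseteq U_n$. So a path
in $U_{n-1}$ with both ends in $U_n$ can be rerouted inside $U_n$, its
length being multiplied by at most $|L|$. Also, every point of $U_{n-1}$ is
within distance $|K|$ of $U_n$. Thus $U_n$ is connected and quasi-isometric
to $U_{n-1}$, and so it has one end.

Let $p(v)$, $v\in\ZZ/2n\ZZ$, run through $p_1,\dots,p_n,p_n,\dots,p_1$, and
set $Z_v:=\s^{p(v)}O_n$. These sets lie in $W_n\setminus W_{n-1}$ and cover
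no point more than twice. Since $p(v\pm1)\in Fp(v)$, they form the required
layout as $n$ varies.

\smallskip

(2) As in the proof of the Sampling Lemma, $SL_2(\FF_2[t^{\pm1}])$ contains
a non-abelian free group. Together with the scalar matrix $t$, it generates
a direct product $\Gamma$ of this free group and $\ZZ$. The group $\Gamma$
acts on
$$A^V\cong\prod_{n\ge1}\bigl(\FF_2[t^{\pm1}]/(t^{2n}-1)\bigr)^2$$
and preserves Haar measure. If $\gamma\ne1$, then for all large $n$ some
entry of $\gamma-1$ is not divisible by $t^{2n}-1$, so $\gamma$ fixes at
most half of the $n$th factor. The action is therefore essentially free, and
its orbit relation is not treeable. The Encoding Lemma identifies this
relation with a Borel subrelation of a restriction of conjugacy of free
minimal sets. This proves the first assertion.

\smallskip

(3) Suppose that $G$ is residually finite. It has normal subgroups $G_0$ of
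arbitrarily large finite index $q$. The group $H\cap G_0$ has one end, and
by Schreier's lemma it has a symmetric generating set with at most $2q|S|$
elements. Carry out (1) and (2) for this subgroup of $G_0$, taking for $Y$ a
free Toeplitz minimal set in $\{0,1\}^{G_0}$. The size of the resulting
alphabet is bounded by a polynomial in $q$. For large $q$ the Two-Letter
Lemma applies and gives the second assertion.
\end{proof}

\begin{TC}
Let $G$ be a countable residually finite group with a finitely generated
subgroup that is not virtually cyclic. Then conjugacy of free Toeplitz
minimal sets in $\{0,1\}^G$ is not hyperfinite.
\end{TC}

\begin{proof}
For non-amenable $G$ this is \cite[Theorem~1.2]{ST17}. A finitely generated
group with zero or two ends is virtually cyclic, and one with infinitely
many ends is not amenable. So if $G$ is amenable, the subgroup has one end,
and the theorem applies.
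\end{proof}

\noindent{\bf Remark.} Folding a cycle onto a path, so that automorphisms of
the full shift can act on it, is the conveyor belt construction of Kim and
Roush \cite{KR90}. Elek and Monod \cite{EM13} used the room provided by a
second dimension to place a free group in the topological full group of a
minimal $\ZZ^2$-system. Here that room lets a long path avoid all the copies
of the shorter ones. Over $\ZZ$ this is impossible, and we do not know
whether $E_1$ is hyperfinite.

\begin{thebibliography}{GLPS25}

\bibitem[AK00]{AK00} S. Adams and A. S. Kechris, {\em Linear algebraic
groups and countable Borel equivalence relations}, J. Amer. Math. Soc.
{\bf 13} (2000), 909--943.

\bibitem[Cl09]{Cl09} J. D. Clemens, {\em Isomorphism of subshifts is a
universal countable Borel equivalence relation}, Israel J. Math. {\bf 170}
(2009), 113--123.

\bibitem[CKL08]{CKL08} E. M. Coven, M. Keane and M. LeMasurier, {\em A
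characterization of the Morse minimal set up to topological conjugacy},
Ergodic Theory Dynam. Systems {\bf 28} (2008), 1443--1451.

\bibitem[DP25]{DP25} K. Deka and B. Peng, {\em Generalized Oxtoby subshifts
and hyperfiniteness}, arXiv:2502.14978.

\bibitem[Do05]{Do05} T. Downarowicz, {\em Survey of odometers and Toeplitz
flows}, Contemp. Math. {\bf 385} (2005), 7--37.

\bibitem[DL22]{DL22} F. Durand and J. Leroy, {\em Decidability of the
isomorphism and the factorization between minimal substitution subshifts},
Discrete Anal. (2022), Paper No.~7.

\bibitem[EM13]{EM13} G. Elek and N. Monod, {\em On the topological full
group of a minimal Cantor $\ZZ^2$-system}, Proc. Amer. Math. Soc. {\bf 141}
(2013), 3549--3552.

\bibitem[Ga00]{Ga00} D. Gaboriau, {\em Co\^ut des relations
d'\'equivalence et des groupes}, Invent. Math. {\bf 139} (2000), 41--98.

\bibitem[GJS16]{GJS16} S. Gao, S. Jackson and B. Seward, {\em Group
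colorings and Bernoulli subflows}, Mem. Amer. Math. Soc. {\bf 241} (2016),
no.~1141.

\bibitem[GLPS25]{GLPS25} S. Gao, R. Li, B. Peng and Y. Sun, {\em Toeplitz
subshifts of finite rank}, arXiv:2504.05582.

\bibitem[HLW06]{HLW06} S. Hoory, N. Linial and A. Wigderson, {\em Expander
graphs and their applications}, Bull. Amer. Math. Soc. {\bf 43} (2006),
439--561.

\bibitem[JKL02]{JKL02} S. Jackson, A. S. Kechris and A. Louveau, {\em
Countable Borel equivalence relations}, J. Math. Log. {\bf 2} (2002), 1--80.

\bibitem[KT97]{KT97} A. Katok and J.-P. Thouvenot, {\em Slow entropy type
invariants and smooth realization of commuting measure-preserving
transformations}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 33} (1997),
323--338.

\bibitem[Ka17]{Ka17} B. Kaya, {\em The complexity of the topological
conjugacy problem for Toeplitz subshifts}, Israel J. Math. {\bf 220} (2017),
873--897.

\bibitem[Kec95]{Kec95} A. S. Kechris, {\em Classical Descriptive Set
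Theory}, Springer, 1995.

\bibitem[Kes59]{Kes59} H. Kesten, {\em Symmetric random walks on groups},
Trans. Amer. Math. Soc. {\bf 92} (1959), 336--354.

\bibitem[KR90]{KR90} K. H. Kim and F. W. Roush, {\em On the automorphism
groups of subshifts}, Pure Math. Appl. Ser. B {\bf 1} (1990), 203--230.

\bibitem[vN56]{vN56} J. von Neumann, {\em Probabilistic logics and the
synthesis of reliable organisms from unreliable components}, Automata
Studies, Princeton Univ. Press, 1956, 43--98.

\bibitem[ST17]{ST17} M. Sabok and T. Tsankov, {\em On the complexity of
topological conjugacy of Toeplitz subshifts}, Israel J. Math. {\bf 220}
(2017), 583--603.

\bibitem[Th03]{Th03} S. Thomas, {\em The classification problem for
torsion-free abelian groups of finite rank}, J. Amer. Math. Soc. {\bf 16}
(2003), 233--258.

\end{thebibliography}

\end{document}
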